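\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{DEF}[THM]{Definition}
\newtheorem*{MAIN}{Main Theorem}
\newtheorem*{ASSH}{Assumption H}
\theoremstyle{remark}
\newtheorem{REM}{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\eR}{\overline{\R}}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Gradient trajectories are o-minimal:\\
an abstract tameness theorem and variable metric inertial flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
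\maketitle

\begin{abstract}
An o-minimal structure on the real field is constructed that is closed under solving gradient systems. It contains the semi-algebraic sets, the exponential function and the Pfaffian closure of the real field. Every trajectory, bounded or not, of the (sub)gradient flow of a definable function is again definable. In particular, all trajectories of all polynomial gradient systems, in all dimensions, belong to one o-minimal structure. The proof rests on an interpolation theorem for Hardy fields, which shows that the sets through which no Hardy curve oscillates are stable under projection.

The result allows for non-smooth and time-dependent objectives, a variable metric and integrable errors. As an application, convergent trajectories of the Heavy-ball flow, the continuous model of iPiano, are proved to be definable above a sharp damping threshold.
\end{abstract}

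\noindent{\footnotesize\textbf{\textit{Keywords ---}} \textit{gradient flow, o-minimal structure, Hardy field, Kurdyka--{\L}ojasiewicz inequality, variable metric, Heavy-ball method}}

\section{Introduction}

Convergence proofs in non-smooth non-convex optimization rely on tame geometry. A lower semi-continuous function that is definable in an o-minimal structure satisfies the Kurdyka--{\L}ojasiewicz (KL) inequality \cite{Loj63,Kur98,BDLS07}, which forces bounded gradient trajectories to have finite length. The same mechanism drives the abstract convergence theorems of Attouch et al.\ \cite{ABS13}, Frankel et al.\ \cite{FGP15} and Ochs \cite{Ochs19}. The last of these lets the objective depend on a changing parameter, and thereby covers inertial methods with a variable metric.

These results start from a tame objective and produce a path of finite length. They do not say whether \emph{the path itself is tame}. A curve of finite length may spiral, or change its active constraints infinitely often. For gradient flows the question has several forms of increasing strength. Thom conjectured that the secants at the limit point converge, and this was proved for analytic functions by Kurdyka, Mostowski and Parusi\'nski \cite{KMP00}. Arnold conjectured the same for the tangents (see \cite{CH24}). The \emph{finiteness conjecture} of Moussu and Kurdyka \cite{Kur98,KMP00} says that a trajectory enters and leaves a tame set only finitely often. The strongest form asks whether trajectories are definable in an o-minimal structure. For general vector fields this goes strictly beyond finiteness: Rolin, Sanz and Sch\"afke \cite{RSS07} found a non-oscillating trajectory that is definable in no o-minimal structure.

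We answer the strongest form for a class of objectives that includes all semi-algebraic and all log-exp functions.

\begin{MAIN}
There is an o-minimal structure $\HH$ on the real field with the following properties.
\begin{enumerate}
\item It contains the exponential function and is equal to its own Pfaffian closure.
\item If $f\colon\R^N\to\R$ is locally Lipschitz and definable in $\HH$, then every locally absolutely continuous solution $x\colon I\to\R^N$ of $\dot x\in-\partial f(x)$, on any interval $I$, is definable in $\HH$. Here $\partial f$ is the Clarke subdifferential.
\end{enumerate}
\end{MAIN}

The structure is explicit. A \emph{Hardy curve} is a curve whose coordinates lie in a common Hardy field, and $\HH$ consists of all sets through which no Hardy curve oscillates. The proof has three ingredients. (i)~Every sequence has a subsequence that lies on a Hardy curve, even when some coordinates of the curve are prescribed. This makes $\HH$ stable under projections. (ii)~Every continuous non-negative function that is not eventually zero has a majorant in a Hardy field that is sharp along a sequence. (iii)~An abstract convergence theorem holds for parametric functions whose parameter follows a Hardy curve.

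They fit together as follows. Suppose that a trajectory meets a Hardy curve infinitely often without merging with it. Divide the difference of the two curves by the majorant from (ii). The quotient is bounded and does not converge. However, it solves a parametric gradient system, which contradicts (iii). For (i) and (ii) we use the theorem of Aschenbrenner, van den Dries and van der Hoeven on maximal Hardy fields \cite{ADH17,ADH23}.

\medskip
The literature contains several partial results. \emph{Non-oscillation} was proved in the plane \cite{KMP00}, under additional hypotheses in dimension three \cite{Sanz98,FS01}, and on surfaces with an isolated singularity \cite{GS11}. On such surfaces the trajectories are also shown to be sub-Pfaffian, hence \emph{definable}; that argument needs the trajectory to have codimension one. \emph{Leading order asymptotics} are obtained in \cite{CH24}. \emph{Trajectories that escape to infinity} are studied in \cite{DJK26}, which also reviews the state of the finiteness conjecture. To our knowledge, definability of the trajectories of polynomial gradient systems was not known in dimension three.

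Our result has two limitations. It concerns continuous time and makes no claim about the iterates of an algorithm. Moreover, $\HH$ does not contain all restricted analytic functions (Remark~\ref{rem:scope}), so arbitrary analytic objectives are not covered.

\medskip
Section~\ref{sec:prelim} collects the facts on definable functions and Hardy fields that we use. Section~\ref{sec:omin} proves the interpolation theorem and the o-minimality of $\HH$. The abstract convergence theorem is given in Section~\ref{sec:conv}. Its conditions are verified for variable metric subgradient flows in Section~\ref{sec:flow}, which completes the proof of the Main Theorem. Section~\ref{sec:hb} treats the Heavy-ball flow.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and definitions}

We write $\norm\cdot$ for the Euclidean norm and $\eR:=\R\cup\{+\infty\}$. An \emph{o-minimal structure} is a sequence of Boolean algebras of subsets of $\R^N$, $N\geq1$, that contains the semi-algebraic sets, is stable under products and coordinate projections, and whose subsets of $\R$ are finite unions of points and intervals. Its sets, and maps whose graphs belong to it, are called \emph{definable}. We use the monotonicity theorem, definable choice and $C^k$ cell decomposition \cite{Dries98}. They imply that the curves of a definable family in a bounded set have uniformly bounded length.

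\begin{DEF}[Generalized gradient]\label{def:grad}
Let $f\colon\R^N\to\eR$ be definable. A definable map $\partial f\colon\R^N\rightrightarrows\R^N$ with $\dom\partial f\subset\dom f$ is a \emph{generalized gradient} of $f$ if the following chain rule holds. Whenever a curve $c$ and the function $f\circ c$ are locally absolutely continuous,
\[
(f\circ c)'(t)=\scal{\xi}{c'(t)}\qquad\text{for almost every $t$ and all }\xi\in\partial f(c(t)).
\]
\end{DEF}

The limiting and the Clarke subdifferential of a lower semi-continuous definable function are generalized gradients. Indeed, by the projection formula \cite{BDLS07}, $\dom f$ has a finite stratification such that every subgradient projects to the gradient of $f$ along the stratum. Almost every $t$ is a limit of other times at which $c$ lies in the same stratum, and this gives the chain rule. Further examples are the gradient of a definable $C^1$ function on an open set and the definable conservative fields of \cite{BP21}.

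\subsection{Hardy fields}

We consider germs at $+\infty$ of real functions of a variable $s$. The word \emph{eventually} means for all sufficiently large $s$. A \emph{Hardy field} is a field of germs of differentiable functions that is closed under differentiation. Its elements have an eventually constant sign, so it is an ordered field. A \emph{Hardy curve} is a tuple of germs from one Hardy field. By Zorn's lemma, every Hardy field is contained in a maximal one.

Throughout, $M$ denotes a maximal Hardy field and $M_\infty:=\{g\in M\,|\,g\to+\infty\}$. The next lemma is standard; see \cite{Ros83,ADH23}.

\begin{LEM}\label{lem:hardy}
\begin{enumerate}
\item $M$ contains $\R$ and $s$. It is closed under $\exp$, and under $\log$ of positive germs.
\item Every $g\in M$ is eventually monotone and, for each $k$, eventually $C^k$. If $g$ is bounded, then $g'$ is integrable and $g^{(k)}\to0$ for $k\geq1$.
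\item For $g,h\in M_\infty$ we have $\lim g'/h'=\lim g/h$. Moreover, $|g^{(k)}|\leq g^{1+\eps}$ eventually, for each $k$ and each $\eps>0$.
\item For $\ell\in M_\infty$, the germs $g\circ\ell^{-1}$, $g\in M$, form a maximal Hardy field.
\end{enumerate}
\end{LEM}

We refer to (iv) as \emph{taking $\ell$ as the new time}. A \emph{differential polynomial} of order at most $d$ over a Hardy field is a polynomial $Q(Y)$ in $Y,Y',\dots,Y^{(d)}$ with coefficients in that field. Let $y$ be eventually $C^k$ for each $k$. If $Q(y)$ is eventually free of zeros for every non-zero $Q$ over a Hardy field $H$, then the quotients $Q_1(y)/Q_2(y)$ form a Hardy field containing $H$ and $y$.

\begin{LEM}[Sj\"odin \cite{Sjo70}, Boshernitzan \cite{Bos86}]\label{lem:large}
Let $H$ be a countable Hardy field and $r$ a continuous function. Some Hardy field containing $H$ contains a germ $y\geq r$.
\end{LEM}
\begin{proof}
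By \cite{Sjo70,Bos86}, every continuous function is eventually dominated by an element of some Hardy field. Hence there is such an element $y$ that exceeds $r$ and the countably many iterated exponentials of $s+|h|$, $h\in H$. Put $y_0=y$ and $y_{i+1}=y_i'/y_i$. By Lemma~\ref{lem:hardy}(iii), $y_{i+1}=(\log y_i)^{1+o(1)}$. So $y_i$ exceeds all elements of $H$ and all powers of $y_{i+1}$. For $Q\neq0$ over $H$, the germ $Q(y)$ is a non-zero polynomial in $y_0,\dots,y_d$ over $H$, and its lexicographically largest monomial dominates the others.
\end{proof}

A \emph{cut} $b$ of $M$ is a partition of $M$ into a lower and an upper side, one of which may be empty. We write $g<b$ or $g>b$ accordingly. The monotone maps $y\mapsto a\pm y$ with $a\in M$, $\exp$ and $\log$ act on cuts. In particular, $|b-a|$ is a positive cut.

A positive cut $z$ is \emph{incomparable} if, for every positive $w\in M$, either $z>Kw$ for all real $K>0$ or $z<w/K$ for all real $K>0$. A cut $b$ is \emph{immediate} if $|b-a|$ is incomparable for no $a\in M$.

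\begin{THM}[Aschenbrenner, van den Dries, van der Hoeven]\label{thm:ADH}
Let $Q\neq0$ be a differential polynomial of order $d$ over $M$. For $\ell\in M_\infty$ write $\delta=\mathrm d/\mathrm d\ell$.
\begin{enumerate}
\item If $b$ is an immediate cut, there are $a,w,q\in M$ with $|b-a|<w$, $q\neq0$, and $\ell\in M_\infty$ such that
\[
Q(a+wY)=q\,\big(1+R(Y,\delta Y,\dots,\delta^dY)\big),
\]
where $R$ is a polynomial whose coefficients tend to $0$.
\item For every sufficiently small $\ell\in M_\infty$ there are $q\in M\setminus\{0\}$, a real polynomial $p\neq0$ and an integer $\nu\geq0$ such that
\[
Q(Y)=q\,\big(p(Y)(\delta Y)^\nu+R(Y,\delta Y,\dots,\delta^dY)\big),
\]
where $R$ is a polynomial whose coefficients are $O(\ell^{-k})$ for every $k$.
\end{enumerate}
\end{THM}

We indicate how these statements appear in the sources. The main theorem of \cite{ADH23} says that $M$ is $H$-closed; in particular it is real closed, $\omega$-free and newtonian. An immediate cut is approximated by a pseudo-Cauchy sequence without pseudolimit in $M$, and (i) says that $Q$ has Newton degree $0$ in this cut. Otherwise $M$ would have a proper immediate differentially algebraic asymptotic extension \cite[Section~11.4]{ADH17}, which is excluded by \cite[Theorem~14.0.2]{ADH17}. Statement (ii) is the description of the Newton polynomial and of its remainder over $\omega$-free fields \cite[Section~13.3]{ADH17}. We use nothing else from this theory.

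\section{An abstract o-minimality theorem}\label{sec:omin}

\begin{DEF}[The structure $\HH$]\label{def:H}
A set $X\subset\R^N$ belongs to $\HH$ if every Hardy curve $h$ in $\R^N$ that satisfies $h(s)\in X$ for arbitrarily large $s$ satisfies $h(s)\in X$ eventually.
\end{DEF}

Theorem~\ref{thm:omin} shows that $\HH$ is an o-minimal structure. We first compare this approach with earlier ones.

\subsection{Relation to other constructions}

\paragraph{Relation to \cite{Wil99,Spe99}.} These works start from sets that are stable under projection, bound their numbers of components, and then prove a theorem of the complement. For $\HH$, complements and the finiteness of subsets of $\R$ are immediate, and all the work lies in the projections. Membership in $\HH$ is tested along single curves. This is what gives access to trajectories of high codimension.

\paragraph{Relation to \cite{RSS07}.} A trajectory is non-oscillating when it does not oscillate against a fixed class of tame sets. Definition~\ref{def:H} tests it against all Hardy curves, including those which satisfy no differential equation. By the example in \cite{RSS07}, the weaker test cannot imply o-minimality.

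\paragraph{Relation to \cite{ADHgaps}.} There, germs are glued together to fill countable gaps in Hardy fields, and cuts are sorted by iterated logarithmic derivatives. We borrow both ideas. The new requirement is that the glued function takes prescribed values exactly, or touches a prescribed graph from one side. The latter is an analogue of Valiron's proximate orders.

\subsection{Analysis}

\subsubsection{Three kinds of cuts}

Let $b_0$ be a cut of $M$. As long as $b_i$ is not immediate, choose $a_i\in M$ such that $|b_i-a_i|$ is incomparable, taking $a_i=0$ whenever possible. Define the sign $\sigma_i$ and the cut $b_{i+1}$ by
\begin{equation}\label{eq:nested}
b_i=a_i+\sigma_i\exp(b_{i+1}).
\end{equation}

\begin{LEM}\label{lem:cuts}
After finitely many initial terms are discarded, one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The cut $b_0$ is immediate.
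\item The upper side of $b_0$ is $M_\infty$.
\item The sequence is infinite. Each $b_i$ exceeds an element of $M_\infty$, and $|b_i-c|>K$ for all $c\in M$ and $K\in\R$. For each $i$, either $(a_i,\sigma_i)=(0,1)$, or $a_i>K\exp(b_{i+1})$ for all real $K>0$.
\end{enumerate}
\end{LEM}
\begin{proof}
If the sequence stops, we have (A). Otherwise $\exp(b_i)$ is incomparable for $i\geq1$, which means that $|b_i-c|>K$ for all $c$ and $K$. Taking $c=a_i$ shows that $b_{i+1}$ exceeds all real numbers. If some $b_i$ with $i\geq2$ exceeds no element of $M_\infty$, we have (B). Finally, let $i\geq2$. If $|a_i|<\exp(b_{i+1})$, then $b_i$ itself is incomparable, so $a_i=0$ and $\sigma_i=1$. Otherwise incomparability and $b_i>0$ give the second alternative in (C).
\end{proof}

\subsubsection{Functions on which a differential polynomial does not vanish}

The next lemma describes, by pointwise inequalities, a large class of functions near a cut on which $Q$ has no zero. These functions need not belong to a Hardy field.

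\begin{LEM}\label{lem:zerofree}
Let $b_0$ be as in \textup{(A)}, \textup{(B)} or \textup{(C)}, let $Q\neq0$ have order $d$, and let $k>d$. After a change of time and a substitution $y=\Phi(s,Y)$, the following holds. For every $K$ there is $T$ such that $Q(y)(s)\neq0$ whenever $s\geq T$ and the $C^k$ function $Y$ is \emph{$K$-admissible} at $s$, in the following sense.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $\Phi=a+wY$ with $|b_0-a|<w$. Admissibility means $|Y^{(j)}|\leq K$ for $0\leq j\leq k$.
\item $\Phi=Y$, and the new time is any sufficiently small element of $M_\infty$. For a suitable real $\Lambda>0$, admissibility means
\[
\Lambda\leq Y\leq s,\qquad Y'\geq s^{-2},\qquad |Y^{(j)}|\leq K\quad(1\leq j\leq k).
\]
\item $\Phi$ is the composition of the maps in \eqref{eq:nested} that sends $b_n$ to $b_0$, for a suitable $n$. For suitable $g_\pm\in M$ with $s^2\leq g_-<b_n<g_+$, where $g_+=+\infty$ if $b_n>M$, admissibility means
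\[
g_-\leq Y\leq g_+,\qquad 1\leq Y'\leq 2Y^2,\qquad |Y^{(j)}|\leq Y^K\quad(1\leq j\leq k).
\]
\end{enumerate}
\end{LEM}
\begin{proof}
Cases (A) and (B) follow directly from Theorem~\ref{thm:ADH}, with $\Lambda$ larger than the real roots of $p$. We consider (C).

\emph{Step 1: choice of $n$ and $g_\pm$.} There is $n\geq d+2$ such that
\begin{equation}\label{eq:good}
a_{n-1}=0\qquad\text{or}\qquad\exp(b_n)<a_{n-1}/(\log a_{n-1})^4 .
\end{equation}
Indeed, suppose that \eqref{eq:good} fails for $n$. Then $|b_n-\log a_{n-1}|<4\log\log a_{n-1}$. Hence $a_n\neq0$ and $a_n/\log a_{n-1}\to1$. By incomparability, $\exp(b_{n+1})<4\log\log a_{n-1}$. So \eqref{eq:good} holds for $n+1$.

Change the time so that $b_n>s^2$. Given an admissible $Y$, put $Y_n=Y$ and
\[
Z_i=\exp(Y_{i+1}),\qquad Y_i=a_i+\sigma_iZ_i\qquad(0\leq i<n),
\]
so that $y=Y_0$. All these maps are monotone. Therefore, by taking $g_\pm$ close to $b_n$, we can transfer any finitely many inequalities between the cuts $b_0,\dots,b_n$ and elements of $M$ to the functions $Y_0,\dots,Y_n$. We transfer \eqref{eq:good} and, for $a_i\neq0$, the inequality $Z_i\leq a_i/10$. If $a_i\neq0=a_{i+1}$, then $b_{i+1}$ is incomparable and smaller than $\log a_i$, so we can also require $Z_i\leq a_i^{1/3}$. Further inequalities are added in Step~4.

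We now have $Y_i\geq Z_i\geq Y_{i+1}\geq s^2$. A non-zero $a_i$ exceeds $\exp(s^2)$, so $a_i'\geq a_i$. All estimates below hold for large $s$, uniformly in $K$-admissible $Y$.

\emph{Step 2: first derivatives.} We show by downward induction on $i$ that $Y_i'\geq1$, that the derivatives of $Y_i$ are bounded by a power of $Y_i$, and that
\begin{equation}\label{eq:half}
0<Z_i'\leq a_i'/2\qquad\text{if }i<n\text{ and }a_i\neq0.
\end{equation}
The bounds for $Y_{i+1}$ give $Z_i'\geq1$ and $|Z_i^{(j)}|\leq Z_i^2$. In view of Lemma~\ref{lem:hardy}(iii), only \eqref{eq:half} needs a proof. For $i=n-1$, \eqref{eq:good} gives $Z_i'\leq2Z_iY_n^2\leq2a_i/(\log a_i)^2$. If $i<n-1$ and $a_{i+1}=0$, then $Z_i'\leq Z_i^2\leq a_i^{2/3}$. If $i<n-1$ and $a_{i+1}\neq0$, then $a_{i+1}\leq2\log a_i$, and so $a_{i+1}'\leq3a_i'/a_i$. By induction,
\[
Z_i'=Z_iY_{i+1}'\leq\tfrac{a_i}{10}\cdot\tfrac32a_{i+1}'\leq\tfrac12a_i'.
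\]

\emph{Step 3: logarithmic coordinates.} Put $c_i=a_i+\log a_i'$ if $a_i\neq0$, and $c_i=0$ otherwise. Define
\[
w_1=\sigma_1Z_1,\qquad w_{i+1}=\log|w_i'|-c_{i+1}\quad(1\leq i\leq d).
\]
Call a function \emph{$i$-negligible} if it and its derivatives up to order $d+1-i$ are bounded by $Z_i^{o(1)}$. By Step~2, the functions $Y_{i+1}$, $\log Y_{i+1}'$ and $1/Y_{i+1}'$ are $i$-negligible. We claim that
\begin{equation}\label{eq:negl}
w_i=\sigma_iZ_i+E_i\quad\text{with an $i$-negligible function $E_i$}\qquad(1\leq i\leq d+1).
\end{equation}
This is clear for $i=1$. If it holds for some $i\leq d$, then $w_i'=\sigma_iZ_iY_{i+1}'(1+e)$ with $e=\sigma_iE_i'/(Z_iY_{i+1}')$. The function $e$ and its derivatives up to order $d-i$ are $O(Z_i^{-1/2})$. Thus $w_i'$ has the sign $\sigma_i$, and
\[
\log|w_i'|=a_{i+1}+\sigma_{i+1}Z_{i+1}+\log Y_{i+1}'+\log(1+e).
\]
If $a_{i+1}=0$, then $\log Y_{i+1}'=Y_{i+2}+\log Y_{i+2}'$ is $(i+1)$-negligible.

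Otherwise write $a=a_{i+1}$, $Z=Z_{i+1}$ and $\theta=Z'/a'$. Then $\log Y_{i+1}'=\log a'+\log(1+\sigma_{i+1}\theta)$, and $0<\theta\leq\min\{1/2,Z^2/a\}$ by Step~2. The derivatives of $\log\theta=Y_{i+2}+\log Y_{i+2}'-\log a'$ are bounded by a power of $\log a$. Hence $|\theta^{(j)}|\leq\theta(\log a)^{K'}$ for some $K'$. This is at most $Z^{o(1)}$ where $a\leq Z^3$, and at most $a^{-1/3}(\log a)^{K'}$ elsewhere. So $\log(1+\sigma_{i+1}\theta)$ is $(i+1)$-negligible, and \eqref{eq:negl} follows.

\emph{Step 4: a dominant monomial.} The functions $X_i=\exp(w_i)$ satisfy
\[
y=a_0+\sigma_0e^{a_1}X_1,\qquad X_i'=\sigma_ie^{c_{i+1}}X_iX_{i+1}.
\]
Hence $y^{(j)}$ is a polynomial over $M$ in $X_1,\dots,X_{j+1}$ of degree one in $X_{j+1}$. These polynomials are algebraically independent. So $Q(y)=\widetilde Q(X_1,\dots,X_{d+1})$ for a polynomial $\widetilde Q\neq0$ over $M$ that does not depend on $Y$ or $g_\pm$.

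Consider two distinct terms of $\widetilde Q$. The logarithm of the modulus of their ratio is $c+\sum_i\nu_iw_i$, with $c\in M$ and integers $\nu_i$ that are not all zero. Let $j$ be the first index with $\nu_j\neq0$. By \eqref{eq:negl} and $Z_{i+1}\leq\log Z_i$, this logarithm equals $c+\nu_j\sigma_jZ_j(1+o(1))$. Since $\exp(b_{j+1})$ is incomparable, we can require in Step~1 one of the inequalities $|c|\leq|\nu_j|Z_j/2$ or $|c|\geq2|\nu_j|Z_j$. Then the logarithm tends to $\pm\infty$. Thus one term of $\widetilde Q$ dominates the sum of the others.
\end{proof}

\subsubsection{The interpolation theorem}

\begin{PROP}\label{prop:touch}
Let $H\subset M$ be a countable Hardy field. Let $b$ be a cut of $M$, and let $C$ be a side of $b$ that is non-empty and has no element closest to $b$. Let $\Gamma\subset\R^2$ be closed, and assume:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item For all $g\in C$ and $h\in M\setminus C$ there are points $(s,\rho)\in\Gamma$ with $s$ arbitrarily large and $\rho$ strictly between $g(s)$ and $h(s)$. If $C=M$, this is required with $h=\pm\infty$, beyond $b$.
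\end{enumerate}
Then some Hardy field containing $H$ contains a germ $y$ whose graph meets $\Gamma$ at arbitrarily large $s$. Assume in addition:
\begin{enumerate}[label=\textup{(T\arabic*)},start=2]
\item For every $g\in C$, the set $\Gamma$ lies eventually strictly on the \emph{correct side} of the graph of $g$. This means below it if $C$ is the upper side of $b$, and above it otherwise.
\end{enumerate}
Then $y$ can be chosen so that, eventually, every point of $\Gamma$ lies on the graph of $y$ or on its correct side.
\end{PROP}
\begin{proof}
\emph{Step 1: reduction.} Let $b=a+\sigma\exp(b_1)$. For large $s$, the map $(s,y)\mapsto(s,\log(\sigma(y-a(s))))$ is a homeomorphism from the open region on one side of the graph of $a$ onto a half-plane. It carries the elements of $C$ in this region onto a side of $b_1$, and it preserves all the hypotheses. Under (T2), the points of $\Gamma$ outside the region are harmless. If $a\in C$, there are eventually none. If $a\notin C$, they are on the correct side of every graph in the region. Moreover, if $y_1$ lies in a Hardy field together with $H$ and $a$, then so does $a+\sigma\exp(y_1)$. By Lemma~\ref{lem:cuts}, we may therefore assume (A), (B) or (C).

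\emph{Step 2: the stages.} Enumerate the non-zero differential polynomials over $H$, and let $Q_J$ be the product of the first $J$ of them. We construct $y$ on consecutive intervals $[T_J,T_{J+1}]$ with $T_J\to\infty$. On the $J$th interval, $y$ will be $C^k$ for some $k$ larger than $J$ and the order of $Q_J$, the function $Q_J(y)$ will have no zero, and the graph of $y$ will meet $\Gamma$. Under (T2), no point of $\Gamma$ will be on its wrong side. Near $T_J$, the function $y$ will agree with an element of $C$. By the remark before Lemma~\ref{lem:large}, this proves the proposition.

In stage $J$ we work in the coordinates of Lemma~\ref{lem:zerofree} for $Q_J$, to which Step~1 applies as well. Call $g\in M$ an \emph{anchor} of the stage if, in these coordinates,
\begin{enumerate}[label=(\Alph*)]
\item $|g|\leq1$;
\item $g=\log s$, or $g=c-1/s$ with a real $c\geq\Lambda+10$;
\item $g_-+10\leq g\leq g_+-10$.
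\end{enumerate}
Every non-empty side of the cut contains anchors. In (A) and (C), every element of $C$ close enough to the cut is an anchor.

It suffices to show the following. Starting on an anchor $g\in C$ at any sufficiently late time $T$, we can touch $\Gamma$ and then pass to an anchor $\tilde g\in C$ of the next stage, along a $K$-admissible function with $K$ independent of $T$.

\emph{Step 3: case \textup{(A)}.} Let $h=\pm1$ be on the other side of the cut. By (T1), choose $(s_*,\rho)\in\Gamma$ between $g$ and $h$ with $s_*>T+2$. Fix a smooth $\beta\colon\R\to[0,1]$ with support in $[-1,1]$ and $\beta(0)=1$. Put
\[
Y_\tau=g+\tau\beta(s-s_*)(h-g),\qquad0\leq\tau\leq1.
\]
The graph of some $Y_\tau$ passes through $(s_*,\rho)$. Since $\Gamma$ is closed, there is a first $\tau$ for which the graph over $[s_*-1,s_*+1]$ meets $\Gamma$. We use this $Y_\tau$. Under (T2), a point of $\Gamma$ on its wrong side would have been met for an earlier $\tau$.

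At a sufficiently late time we then pass from $g$ to $\tilde g$ by a convex combination, with a translate of a fixed cut-off function as weight. This respects (T2). All these functions are $K$-admissible by Lemma~\ref{lem:hardy}(ii).

\emph{Step 4: cases \textup{(B)} and \textup{(C)}.} Fix a smooth convex function $\mu$ with $\mu(t)=\max\{t,0\}$ for $|t|\geq1$. Put
\[
p\vee q:=q+\mu(p-q),\qquad p\wedge q:=p-\mu(p-q).
\]
Then $0\leq p\vee q-\max\{p,q\}\leq1$ and $0\leq\min\{p,q\}-p\wedge q\leq1$, and both differences vanish where $|p-q|\geq1$. The derivatives of $p\vee q$ and $p\wedge q$ are convex combinations of $p'$ and $q'$.

Through a point $(s_*,\tau)$ we draw a slow curve $S$ and a fast curve $P$:
\[
\begin{array}{lll}
\text{(B)}&S=\tau+1/s_*-1/s,&P=\tau+s-s_*,\\[1mm]
\text{(C)}&S=\tau+s-s_*,&P=(1/\tau+s_*-s)^{-1}.
\end{array}
\]
In (C) we set $P=+\infty$ from its pole on. Let $p$ be an anchor plus a constant in $[-5,5]$. For $s\geq T$ with $T$ large, we have $s^{-2}\leq p'\leq1$ in (B) and $1\leq p'\leq p^2$ in (C). By comparison, on $[T,\infty)$,
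\begin{equation}\label{eq:compare}
\tau\leq p(s_*)\ \Rightarrow\ \min\{S,P\}\leq p,\qquad\quad
\tau\geq p(s_*)\ \Rightarrow\ \max\{S,P\}\geq p.
\end{equation}

Let $h$ be an anchor on the other side of the cut, or $h=+\infty$ if that side is empty. If $h=c-1/s$ in (B), take $c\geq g(T)+10$. By (T1), choose $(s_*,\rho)\in\Gamma$ between $g$ and $h$ with $s_*$ large. Define
\[
\begin{array}{lll}
Y_\tau=g\vee(S\wedge P),&\tau\text{ increasing from }g(s_*)-3\text{ to }\rho+3,&\text{if }g<h,\\[1mm]
Y_\tau=g\wedge(S\vee P),&\tau\text{ decreasing from }g(s_*)+3\text{ to }\rho-3,&\text{if }g>h.
\end{array}
\]
This family is continuous in $\tau$. By \eqref{eq:compare}, its first member is $g$, and all members stay within distance $5$ of the region between $g$ and $h$. Its last member has passed the point $(s_*,\rho)$.

Each of $g$, $S$, $P$ influences $Y_\tau$ only where it is within distance $4$ of $Y_\tau$. There it satisfies the required bounds on the first derivative, and its higher derivatives are bounded by a constant in (B) and by a power of $Y_\tau$ in (C). Hence $Y_\tau$ is $K$-admissible, with $K$ depending only on $k$ and $\mu$.

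If $s_*$ is large, then $P(T)\leq g(T)-2$ when $g<h$, and $S(T)\geq g(T)+2$ when $g>h$. So $Y_\tau=g$ near $T$. There is also $s_1>s_*$ such that $Y_\tau=g+\kappa_\tau$ on $[s_1,\infty)$ for all $\tau$. The constants $\kappa_\tau$ vanish, except in (B) with $g=c-1/s$, where they are non-negative and bounded. In all cases $g+\kappa_\tau\in C$. Under (T2), we enlarge $s_1$ so that beyond $s_1$ the set $\Gamma$ is on the correct side of all these functions. As in Step~3, we use the first $\tau$ for which the graph of $Y_\tau$ over $[T,s_1]$ meets $\Gamma$.

It remains to pass from $g^*=g+\kappa_\tau$ to an anchor $\tilde g\in C$ of the next stage. Choose $\tilde g$ between $g^*$ and the cut, with $|\tilde g-g^*|\geq5$. In (B) we take the next time to be at most $\sqrt s$. Then $\tilde g'\geq s^{-2}$ eventually, and the derivatives of $\tilde g$ tend to $0$. Wait until all eventual inequalities for $\tilde g$ are valid, and draw $S$ and $P$ through a much later point of the graph of $g^*$. Use
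\[
\tilde g\wedge(g^*\vee P)\quad\text{if }g^*<\tilde g,\qquad\qquad
\tilde g\vee(g^*\wedge S)\quad\text{if }g^*>\tilde g.
\]
This function starts on $g^*$, ends on $\tilde g$, and is $K$-admissible as before. It is at most $\tilde g$ in the first case and at least $\tilde g$ in the second, so it respects (T2).
\end{proof}

\begin{THM}[Interpolation and sharp majorants]\label{thm:interp}
Let $H$ be a countable Hardy field.
\begin{enumerate}
\item Let $s_j\to\infty$ and $\rho_j\in\R$. Some Hardy field containing $H$ contains a germ $y$ with $y(s_j)=\rho_j$ for infinitely many $j$.
\item Let $r\geq0$ be continuous and not eventually zero. Some Hardy field containing $H$ contains a germ $m>0$ with $0<\limsup_{s\to\infty}r/m\leq1$.
\end{enumerate}
\end{THM}
\begin{proof}
(i) Take $M\supset H$, and suppose that no element of $M$ has the required property. Let $b$ be the cut whose upper side consists of the $g$ with $g(s_j)>\rho_j$ for all large $j$. Every other $h\in M$ satisfies $h(s_j)<\rho_j$ for infinitely many $j$. So $\Gamma=\{(s_j,\rho_j)\,|\,j\geq1\}$ satisfies (T1) for either non-empty side. As $M$ is densely ordered without endpoints, one side is non-empty and has no element closest to $b$. Apply Proposition~\ref{prop:touch}.

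(ii) By Lemma~\ref{lem:large}, choose $M\supset H$ such that $C=\{g\in M\,|\,g\geq r\text{ eventually}\}$ is non-empty. If $C$ has a least element $m$, then $m>0$ and $m/2\notin C$, and we are done. Otherwise the graph of $r$ satisfies (T1) and (T2) for the cut with upper side $C$. Proposition~\ref{prop:touch} gives $m\geq r$ with equality at arbitrarily large $s$. Since $m$ is not eventually zero, it is eventually positive.
\end{proof}

\subsubsection{The o-minimality theorem}

\begin{THM}\label{thm:omin}
\begin{enumerate}
\item $\HH$ is an o-minimal structure.
\item Let $u$ be a tuple from a maximal Hardy field $M$, and let $G$ be a real function that is definable in $\HH$ and defined at $u(s)$ eventually. Then $G(u)\in M$.
\item $\HH$ contains the exponential function and is equal to its Pfaffian closure.
\end{enumerate}
\end{THM}
\begin{proof}
(i) A set belongs to $\HH$ exactly when every Hardy curve is eventually inside it or eventually outside it. Hence $\HH$ is stable under Boolean operations and products, and it contains the semi-algebraic sets. Testing $X\subset\R$ with the curves $\pm s$ and $c\pm1/s$ shows that its boundary is bounded and has no accumulation point. So the boundary is finite.

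Let $X\subset\R^{N+1}$ belong to $\HH$. Let $h$ be a Hardy curve that meets the projection of $X$ to $\R^N$ at times $s_j\to\infty$. Choose $\rho_j$ with $(h(s_j),\rho_j)\in X$. Apply Theorem~\ref{thm:interp}(i) to the countable Hardy field generated by $h$. It gives a Hardy curve $(h,y)$ that meets $X$ at arbitrarily large times. This curve lies in $X$ eventually, so $h$ lies in the projection eventually.

(ii) Each germ $G(u)$ is eventually zero or eventually non-zero, so these germs form a field containing $M$. By cell decomposition, $u(s)$ lies eventually in a $C^1$ cell on which $G$ is $C^1$. Hence $G(u)'$ is a definable function of $(u,u')$. The field is therefore a Hardy field, and it equals $M$ by maximality.

(iii) The graph of $\exp$ belongs to $\HH$ by Lemma~\ref{lem:hardy}(i). The Pfaffian closure \cite{Spe99} is obtained by repeatedly adjoining Rolle leaves. Such a set $L$ is a leaf of a definable non-singular integrable $1$-form $\omega$ of class $C^1$ on a definable open set $U$, and every $C^1$ path in $U$ with both ends in $L$ is tangent to $\ker\omega$ somewhere. Let a Hardy curve $h$ meet $L$ at arbitrarily large times. Then $h$ lies in $U$ eventually, and $\omega(h)h'$ has arbitrarily large zeros. By (ii), $\omega(h)h'$ vanishes eventually, so $h$ stays in $L$.
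\end{proof}

From now on, \emph{definable} means definable in $\HH$.

\begin{REM}\label{rem:scope}
The losses of finite networks built from polynomials, ReLU, sigmoid, softmax and cross-entropy are definable. On the other hand, by Theorem~\ref{thm:omin}(ii), a definable germ lies in every maximal Hardy field. It is therefore differentially algebraic \cite{Bos82}. This is why $\HH$ does not contain all restricted analytic functions.
\end{REM}

\section{An abstract convergence theorem for parametric functions}\label{sec:conv}

Let $\F\colon\R^D\times\R^N\to\eR$ be definable, with a generalized gradient $\partial\F$. We write its elements as $(w,v)\in\R^D\times\R^N$. Consider a parameter curve $u$ in $\R^D$ and a bounded curve $z$ in $\R^N$. We suppose that $z$ and $\F(u,z)$ are locally absolutely continuous.

\begin{ASSH}
There are constants $\alpha,\beta>0$ and a function $\eps\geq0$ such that, for almost every large $s$, some $(w,v)\in\partial\F(u(s),z(s))$ satisfies the first two of the following conditions, and the third one holds.
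\begin{enumerate}[label=\textup{(H\arabic*)}]
\item \textup{(Descent condition)} $\scal v{z'}\leq-\alpha\norm v^2+\eps\norm v$.
\item \textup{(Relative error condition)} $\norm{z'}\leq\beta\norm v+\eps$.
\item \textup{(Parameter condition)} $(u,\eps)$ is a Hardy curve, and $\eps$ is integrable at $+\infty$.
\end{enumerate}
\end{ASSH}

\paragraph{Relation to \cite{Ochs19}.} The use of a parametric function follows \cite{Ochs19}, where the parameter is bounded and the values of $\F$ decrease. Here $u$ may be unbounded, and the values may increase, because (H1) constrains only the motion of $z$. Condition (H3) compensates for this. Step~2 of the proof below is a parametric form of the talweg construction \cite{Kur98,BDLM10}, and Step~3 builds a control function in the spirit of \cite{KMP00}.

\begin{THM}\label{thm:conv}
Under Assumption~H, $\int^\infty\norm{z'}\,\mathrm ds<\infty$. In particular, $z$ converges.
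\end{THM}
\begin{proof}
Let $M$ contain $u$ and $\eps$, and fix a ball $B$ containing the curve $z$. A \emph{jet} at time $s$ is a tuple $(\zeta,\phi,w,v)$ with $\zeta\in B$, $\phi=\F(u(s),\zeta)$ and $(w,v)\in\partial\F(u(s),\zeta)$. We call $\phi$ its value. A \emph{band} is a set $\{(s,\phi)\,|\,c(s)<\phi<\tilde c(s)\}$ with $c,\tilde c\in M\cup\{\pm\infty\}$. All statements refer to large $s$.

\emph{Step 1: the dependence on time is integrable.} Let $G(s,\phi)$ be a definable function of $\phi$ and of finitely many germs from $M$. Suppose that $G$ is bounded and $C^1$ on a band, with $G_\phi>0$. We claim that there is a positive integrable $e\in M$ such that
\begin{equation}\label{eq:time}
|G_s+G_\phi\scal w{u'}|\leq e\,(1+G_\phi\norm v)
\end{equation}
for all jets with value in the band.

Let $e^*(s)$ be the smaller of $1$ and the supremum of $|G_s+G_\phi\scal w{u'}|/(1+G_\phi\norm v)$ over these jets. By definable choice and Theorem~\ref{thm:omin}(ii), $e^*\in M$, and there is a curve of jets with coordinates in $M$ along which the quotient is at least $e^*/2$. Along this curve, the chain rule gives
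\[
G_s+G_\phi\scal w{u'}=\tfrac{\mathrm d}{\mathrm ds}G(s,\phi)-G_\phi\scal v{\zeta'}.
\]
Hence $e^*/2\leq|\frac{\mathrm d}{\mathrm ds}G(s,\phi)|+\norm{\zeta'}$. Both $G(s,\phi)$ and $\zeta$ are bounded and have coordinates in $M$, so $e^*$ is integrable. In particular $e^*<1$ eventually, which proves \eqref{eq:time}.

We may take $e\geq\eps$. Write $\psi(s)=\F(u(s),z(s))$. By the chain rule, \eqref{eq:time} and (H1), for almost every $s$ with $(s,\psi(s))$ in the band,
\begin{equation}\label{eq:decrease}
\tfrac{\mathrm d}{\mathrm ds}G(s,\psi)\leq e+G_\phi\norm v\,(2e-\alpha\norm v).
\end{equation}

\emph{Step 2: desingularization.} Let $\lambda(s,\phi)$ be the infimum of $\norm v$ over the jets at time $s$ with value $\phi$. For fixed $s$, a definable curve of jets that is parametrized by its value satisfies
\begin{equation}\label{eq:talweg}
1=\scal v{\zeta_\phi}\leq\norm v\,\norm{\zeta_\phi}
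\end{equation}
almost everywhere. It follows that $\lambda(s,\cdot)$ vanishes on no interval. Otherwise, definable choice would give a definable family of such curves with $\norm v$ arbitrarily small, and hence of unbounded length in $B$.

Where $0<\lambda<\infty$, choose definably a jet with $\norm v\leq2\lambda$, and denote its position by $\zeta(s,\phi)$. Apply cell decomposition in the variables $(u,\phi)$, and recall that $u(s)$ lies eventually in one cell. We obtain germs $c_1<\dots<c_n$ in $M$, with $n\geq1$, such that each of the $n+1$ bands they delimit either contains no value of a jet or consists of such values. On a band of the second kind we can arrange that $\lambda>0$, that the chosen jet is $C^1$, that each coordinate of $\zeta_\phi$ has constant sign, and that $\norm{\zeta_\phi}_1$ is monotone in $\phi$.

With suitable signs, the function $G=2\sum_i\pm\zeta_i$ has $G_\phi=2\norm{\zeta_\phi}_1$. Its oscillation on the band is at most a constant $K$. By \eqref{eq:talweg}, $\lambda G_\phi\geq1$. Since $G_\phi$ is monotone and $G$ is bounded, $G_\phi$ does not decrease on the way from $\phi$ to one of the finite ends of the band. Hence $G_\phi\min_j|\phi-c_j|\leq K$. Thus every jet with value in the band satisfies
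\begin{equation}\label{eq:KL}
G_\phi\norm v\geq1\qquad\text{and}\qquad\min_j|\phi-c_j|\leq K\norm v.
\end{equation}

\emph{Step 3: a bounded control function.} Let $e$ be as in Step~1 for all the functions $G$ of Step~2, and put $\ell=4Ke/\alpha$. If $\min_j|\psi-c_j|>\ell$, then $\alpha\norm v\geq4e$ by \eqref{eq:KL}. Therefore \eqref{eq:decrease} gives
\begin{equation}\label{eq:fast}
\tfrac{\mathrm d}{\mathrm ds}G(s,\psi)\leq e-\tfrac\alpha2\norm v.
\end{equation}
Next, apply Step~1 to the functions $(\phi-c_j)/\ell$ on the bands $|\phi-c_j|<2\ell$. This gives an integrable $e_1\geq e$ in $M$. If $|\psi-c_j|<2\ell$, then \eqref{eq:decrease} yields
\begin{equation}\label{eq:slow}
\frac\ell{e_1}\Big(\frac{\psi-c_j}{\ell}\Big)'\leq\ell+2\norm v-\frac\alpha{e_1}\norm v^2\leq\ell+\frac{9e_1}{4\alpha}-\norm v.
\end{equation}

Write $[\phi]_a^b$ for the projection of $\phi$ onto $[a,b]$. Put $c_0=-\infty$ and $c_{n+1}=+\infty$, and let $G_j$ be the function of Step~2 on the band between $c_j$ and $c_{j+1}$. Define
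\[
V=\sum_jG_j\big(s,[\psi]_{c_j+\ell}^{c_{j+1}-\ell}\big)+\frac\ell{e_1}\sum_{j=1}^n\Big[\frac{\psi-c_j}\ell\Big]_{-2}^{2}.
\]
The first sum runs over the bands of values that are wider than $2\ell$. The function $V$ is bounded and locally absolutely continuous.

Where a projection is at an endpoint, the corresponding term equals a bounded element of $M$, so its derivative is almost everywhere bounded by an integrable function. The derivative of the bounded germ $\ell/e_1$ is integrable too. All other terms obey \eqref{eq:fast} or \eqref{eq:slow}, and for almost every $s$ there is at least one such term. With (H2), we obtain $V'\leq e_2-\kappa\norm{z'}$ for an integrable $e_2$ and a constant $\kappa>0$. Integration finishes the proof.
\end{proof}

\section{Variable metric subgradient flows}\label{sec:flow}

Let $I\subset\R$ be an interval and let $\Omega\subset\R^N$ be definable. Let $f\colon\R\times\R^N\to\eR$ be definable, with a generalized gradient $\partial f$. We consider
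\begin{equation}\label{eq:flow}
A(t,x)\,\dot x+\xi=E(t,x),\qquad(\omega,\xi)\in\partial f(t,x).
\end{equation}
The metric $A$ and the error term $E$ are definable maps on $I\times\Omega$ with the following properties.
\begin{itemize}
\item The matrices $A(t,x)$ are symmetric, with eigenvalues in a fixed compact subset of $(0,\infty)$. Either $A$ does not depend on $x$, or $\Omega$ is bounded and $A$ is Lipschitz in $x$, uniformly in $t$.
\item $E(t,\cdot)$ is Lipschitz with a constant $L(t)$, where $L$ is definable and integrable over $I$.
\end{itemize}
A \emph{trajectory} is a curve $x\colon I\to\Omega$ such that $x$ and $t\mapsto f(t,x(t))$ are locally absolutely continuous and, for almost every $t$, \eqref{eq:flow} holds with some $(\omega,\xi)$. We assume neither uniqueness of trajectories nor a lower bound on $f$.

\paragraph{Verification of Assumption H.} Let $x$ be a trajectory. Let $(\tau,h,m)$ be a Hardy curve in $I\times\Omega\times(0,\infty)$ with $\tau'\neq0$. We observe the trajectory with the clock $\tau$, from the moving point $h$, at the scale $m$:
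\begin{equation}\label{eq:z}
z(s):=\frac{x(\tau(s))-h(s)}{m(s)}.
\end{equation}
Translations and dilations are gradient fields, so this change of frame preserves the gradient structure up to an integrable error.

\begin{PROP}\label{prop:verify}
Suppose that $z$ is bounded. If $A$ depends on $x$, suppose also that $m$ is bounded. Then $z$ satisfies Assumption~H.
\end{PROP}
\begin{proof}
Put $\bar A=A(\tau,h)$, $\bar E=E(\tau,h)$ and
\[
\kappa=\frac{\tau'}{m^2},\qquad p=\frac{\bar Ah'-\tau'\bar E}m,\qquad B=\frac{m'}m\bar A.
\]
By Theorem~\ref{thm:omin}(ii), $u=(\kappa,\tau,h,m,p,B)$ is a Hardy curve. For parameters with $\kappa\neq0$, define
\[
\F(u,z)=\kappa f(\tau,h+mz)+\scal pz+\tfrac12\scal{Bz}z,
\]
and put $\F=+\infty$ otherwise. Differentiate this expression formally, with the elements of $\partial f$ in place of $\nabla f$. The result is a generalized gradient of $\F$, by the chain rule for $f$. Its $z$-component is $v=\kappa m\xi+p+Bz$. The function $\F(u,z)$ is locally absolutely continuous along \eqref{eq:z}.

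Evaluate $A$, $E$ and $\xi$ on the trajectory. Then \eqref{eq:flow} reads $A(mz'+m'z+h')=\tau'(E-\xi)$, that is,
\[
Az'=-v+\frac{(\bar A-A)(h'+m'z)}m+\frac{\tau'(E-\bar E)}m.
\]
The last term is $O(|\tau'|L(\tau))$, which is integrable. The middle term vanishes if $A$ does not depend on $x$. Otherwise it is $O(\norm{h'}+|m'|)$, which is integrable because $h$ and $m$ are bounded. The bounds on the eigenvalues of $A$ now give (H1)--(H3).
\end{proof}

\begin{THM}\label{thm:main}
Every trajectory of \eqref{eq:flow} is definable in $\HH$.
\end{THM}
\begin{proof}
Let $(\tau,h)$ be a Hardy curve that meets the graph of $x$ at arbitrarily large $s$. Then $(\tau,h)\in I\times\Omega$ eventually. We have to show that $r=\norm{x\circ\tau-h}$ vanishes eventually. If $\tau$ is constant, this is clear, since $h-x(\tau)$ is then a Hardy curve.

Let $\tau'\neq0$, and suppose that $r$ does not vanish eventually. Theorem~\ref{thm:interp}(ii) gives a Hardy curve $(\tau,h,m)$ with $m>0$ and $0<\limsup r/m\leq1$. If $\Omega$ is bounded, then so is $r$, and hence so is the monotone germ $m$. By Proposition~\ref{prop:verify} and Theorem~\ref{thm:conv}, the curve $z$ in \eqref{eq:z} converges. It has arbitrarily large zeros, so its limit is $0$. This contradicts $\limsup\norm z>0$.
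\end{proof}

The Main Theorem follows from Theorems~\ref{thm:omin} and~\ref{thm:main}, with $A$ the identity, $E=0$ and $\Omega=\R^N$. The general theory of o-minimal structures now applies to trajectories.

\begin{COR}\label{cor:tame}
Let $x$ be a trajectory of \eqref{eq:flow}, and let $T=\sup I\leq\infty$.
\begin{enumerate}
\item For every definable family of sets $(X_p)_p$, the number of connected components of $\{t\,|\,x(t)\in X_p\}$ is finite and bounded independently of $p$.
\item For each $k$, the curve $x$ is $C^k$ outside a finite set. Every definable function of $(t,x,\dot x)$ is monotone near $T$. If $\dot x$ does not vanish identically near $T$, the unit tangent has finite length near $T$ and converges. If $x$ is not identically equal to a given point $\bar x$ near $T$, the same holds for $(x-\bar x)/\norm{x-\bar x}$.
\item Let $x_1,\dots,x_k$ be trajectories of possibly different systems \eqref{eq:flow}. For every definable set $X$, the set
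\[
\{(t_1,\dots,t_k)\,|\,(x_1(t_1),\dots,x_k(t_k))\in X\}
\]
has finitely many connected components.
\item Every proper lower semi-continuous function that is obtained from trajectories and definable functions by compositions, partial infima and partial suprema is a KL function.
\end{enumerate}
\end{COR}
\begin{proof}
All the sets and maps involved are definable. Statements (i)--(iii) follow from cell decomposition and the monotonicity theorem \cite{Dries98}, and (iv) follows from \cite{BDLS07}.
\end{proof}

Parts (i) and (ii) contain the finiteness conjecture and the conjectures of Thom and Arnold for definable objectives, at finite points and at infinity. They also show that the pattern of active constraints or of non-zero coordinates changes only finitely often, with no non-degeneracy assumption. By (iv), the KL hypothesis of \cite{ABS13,Ochs19} holds for objectives whose variables include the stopping times of gradient flows. Finally, Theorem~\ref{thm:main} can be iterated: the objective or the metric of one flow may be built from trajectories of others.

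\begin{REM}
Uniform bounds on the eigenvalues of the metric are not enough. On $\R^2\setminus\{0\}$, let $A^{-1}$ have the matrix $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ in the orthonormal polar frame. This metric is semi-algebraic, and the trajectories for $f=\frac12\norm x^2$ are logarithmic spirals. They satisfy (H1) and (H2) with $\F=f$ and $\eps=0$. So descent and relative error conditions in a fixed frame give finite length, but not definability.
\end{REM}

\section{The Heavy-ball flow}\label{sec:hb}

For a smooth objective, iPiano \cite{OCBP14,Ochs19} is a discretization of
\begin{equation}\label{eq:hb}
\ddot x+\gamma\dot x+\nabla f(x)=0,\qquad\gamma>0.
\end{equation}
Let $f\colon\R^N\to\R$ be definable and $C^3$. Every solution on $[0,\infty)$ with bounded $(x,\dot x)$ converges to a critical point $x^*$, and its velocity tends to $0$ \cite{BBJ15}. Under strong damping, \eqref{eq:hb} is exactly a variable metric gradient flow in phase space.

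\begin{THM}\label{thm:hb}
If $\gamma^2>4\lambda_{\max}(\nabla^2f(x^*))$, then such a solution is definable in $\HH$. The constant $4$ cannot be lowered.
\end{THM}
\begin{proof}
Put $\Psi(x)=\frac{\gamma^2}8\norm x^2-f(x)$ and $p=\dot x+\frac\gamma2x$. Then
\[
\dot x=p-\tfrac\gamma2x,\qquad\dot p=\nabla\Psi(x)-\tfrac\gamma2p.
\]
Define
\[
W(x,p)=\tfrac\gamma4\norm p^2-\scal{p-\tfrac\gamma2x}{\nabla\Psi(x)}-\tfrac\gamma2\Psi(x).
\]
A direct computation gives
\[
\nabla^2\Psi(x)\,\dot x=-\nabla_xW,\qquad\dot p=-\nabla_pW.
\]
By assumption, the metric $\operatorname{diag}(\nabla^2\Psi(x),\mathrm{id})$ is positive definite and Lipschitz on a closed ball around $(x^*,\frac\gamma2x^*)$. The solution stays in this ball on some interval $[t_0,\infty)$, and it is definable there by Theorem~\ref{thm:main}. On $[0,t_0]$, apply Theorem~\ref{thm:main} on a large ball, with the zero objective, the identity metric and the whole vector field as the error term $E$.

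For $f(x)=\frac L2x^2$ on $\R$ and $\gamma^2<4L$, every non-zero solution has infinitely many isolated zeros. It is therefore definable in no o-minimal structure.
\end{proof}

\section{Conclusion}

We have shown that the sets through which no Hardy curve oscillates form an o-minimal structure, and that this structure contains the trajectories of its own subgradient flows. For semi-algebraic and log-exp problems, the path of a gradient flow is thus as tame as the objective. This remains true with a time-dependent objective, a Lipschitz variable metric, integrable errors or sufficiently damped inertia.

Two questions remain open. To cover all real analytic objectives, our method would need a version of Theorem~\ref{thm:ADH} for Hardy fields closed under restricted analytic functions. Furthermore, we treat each trajectory as a function of time, and we do not know whether the flow, as a function of time and initial point, is definable in some o-minimal structure.

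\end{document}
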